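\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\sfA{\mathsf{A}}
\def\sfC{\mathsf{C}}
\def\sfD{\mathsf{D}}
\def\sfL{\mathsf{L}}
\def\sfT{\mathsf{T}}
\def\pp{\mathfrak{p}}
\def\perf{\mathrm{perf}}
\def\cl{\mathrm{cl}}
\def\hP{\widehat{P}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Modu}{\mathsf{Mod}}
\DeclareMathOperator{\QCoh}{QCoh}
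\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\NC}{NC}

\title[Localising subcategories and non-crossing partitions]{On localising subcategories, the graded dual numbers, and non-crossing partitions of chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent We classify, by non-crossing partitions, the localising subcategories of the unbounded derived category of graded modules over the dual numbers, with coefficients in any commutative noetherian ring. This is one case of a dichotomy for representations of a totally ordered set. If the set does not contain two infinite descending sequences, one lying below the other, then non-crossing partitions classify the localising subcategories. If it does, then the localising subcategories form a proper class. We also obtain proper classes for the projective line and for exterior algebras on at least two generators, and we classify the thick subcategories of perfect complexes for every totally ordered set and every commutative ring.
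\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a commutative noetherian ring the thick subcategories of the perfect complexes and the localising subcategories of the unbounded derived category are both governed by the prime spectrum \cite{NeeChro}. In representation theory the spectrum is often replaced by a lattice of non-crossing partitions. Ingalls and Thomas \cite{IT} proved this for thick subcategories over a Dynkin quiver, and Antieau and Stevenson \cite{AS} combined the two pictures to classify the thick and the localising subcategories for a Dynkin quiver over a commutative noetherian ring.

Gratz and Stevenson \cite{GS} carried the classification of thick subcategories over to an infinite quiver. They showed that the thick subcategories of $\sfD^{\mathrm b}(\gr k[x]/(x^2))$, or equivalently of the perfect complexes of representations of the ordered set $\ZZ$, correspond to the non-crossing partitions of $\ZZ$ with one point at infinity. Related classifications for discrete cluster categories appear in \cite{GZ}. In their final section Gratz and Stevenson ask for the localising subcategories of the unbounded derived categories, point out that it is not known whether these form a set, and predict a version of their theorem with coefficients. They also mention van Roosmalen's observation that their ideas apply to larger examples of type $A$.

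The question of size is a general one. Bousfield classes in a well generated tensor triangulated category form a set \cite{IK}, but it is recorded in \cite{AS} that no compactly generated category was known to have a proper class of localising subcategories, and we are not aware of a later example. Even for the projective line the question was left open by Krause and Stevenson \cite{KS}, who classified the localising subcategories that are kernels of suitable cohomological functors and asked whether there are others.

In this paper we treat all totally ordered sets $P$ at once. Let $A$ be a non-zero commutative noetherian ring, and write $\sfD(AP)$ for the derived category of representations of $P$ in $A$-modules. Our main result, Corollary~\ref{cor_dichotomy}, says that everything depends on whether $P$ has a subset of order type $\omega^*+\omega^*$, that is, a subset
\[
\cdots<p_2<p_1<p_0<\cdots<q_2<q_1<q_0 .
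\]
If it has none, then there is a lattice isomorphism
\[
\Loc(\sfD(AP))\cong \Map(\Spec A,\NC^{\cl}(\hP)),
\]
where $\NC^{\cl}(\hP)$ consists of the non-crossing partitions of the set of cuts of $P$ whose blocks are closed under infima. If it has one, then the localising subcategories of $\sfD(AP)$ form a proper class. No axioms beyond ZFC are used.

The first alternative applies to $\ZZ$ and solves the problem posed in \cite{GS}, for both $A[x]/(x^2)$ and $A[y]$; see Corollary~\ref{cor_dual}. The second applies to $\mathbb Q$, to $\mathbb R$, and already to two consecutive copies of $\ZZ$. Its proof also yields a proper class of localising subcategories in $\sfD(\QCoh\PP^1)$, which answers the question in \cite{KS}, and shows that the dual numbers are the only exterior algebra on a positive number of generators for which there is a set. Thick subcategories are insensitive to the dichotomy: Theorem~\ref{thm_thick} extends the main theorem of \cite{GS} to every totally ordered set and every commutative ring. That theorem is deduced from \cite{AS} by limit arguments.

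The arc model we use is that of \cite{GS}, and the idea of looking for indecomposable summands of large complexes comes from \cite[Section~5]{GS}. The proper classes are built from large bricks. Large bricks for the Kronecker quiver are familiar from the work of Ringel \cite{RiWild}, and our way of producing them is a diagonalisation of the kind used by Shelah \cite{She} to construct rigid abelian groups; see \cite{GT} for this circle of ideas. The additional point is that a \emph{complete} brick behaves like a simple object with respect to transfinite extensions. This gives a transfinite form of Ringel's simplification \cite{RiSpecies}.

Section~\ref{sec_prelim} sets up notation and states the results we quote. In Section~\ref{sec_split} we find indecomposable summands, and in Section~\ref{sec_class} we deduce the classifications. The other half of the dichotomy is proved in Section~\ref{sec_proper}. Section~\ref{sec_more} deals with more than one generator.

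\section{Preliminaries and notation}\label{sec_prelim}

Throughout, $k$ is a field, $A$ is a commutative ring, and $P$ is a chain, by which we mean a totally ordered set. Tensor products are derived.

\subsection{Cuts and arcs}

A \emph{cut} of $P$ is a downward closed subset. The cuts form a complete chain $\hP$ under inclusion, with least element $-\infty=\varnothing$ and greatest element $\infty=P$. For $p\in P$ put $p^-=\{q\mid q<p\}$. The cuts $p^-$ and the cut $\infty$ are called \emph{regular}; they form a copy $P_\infty$ of $P\sqcup\{\infty\}$. All other cuts are \emph{singular}. If a non-empty set of cuts has no least element, then its intersection is singular.

\begin{defn}
The chain $P$ is \emph{almost well-ordered} if it has no subset of order type $\omega^*+\omega^*$.
\end{defn}

\begin{lem}\label{lem_awo}
A chain is almost well-ordered if and only if it has at most one singular cut. If it has exactly one, say $\nu$, then $P\setminus\nu$ has a coinitial descending sequence, and for $q\notin\nu$ the set of cuts containing $q$ is well-ordered.
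\end{lem}
\begin{proof}
A strictly descending sequence $(p_n)$ is coinitial in the complement of the singular cut $\bigcap_n p_n^-$. So a copy of $\omega^*+\omega^*$ gives two singular cuts. Conversely, if $c<d$ are singular, then $d\setminus c$ and $P\setminus d$ are non-empty and have no least element, so each contains a copy of $\omega^*$. If $\nu$ is the only singular cut, then every strictly descending sequence is coinitial in $P\setminus\nu$. A non-empty set of cuts containing $q\notin\nu$ has intersection different from $\nu$, and so has a least element.
\end{proof}

Thus the almost well-ordered chains are the ordered sums $\alpha+(\cdots+\beta_2+\beta_1+\beta_0)$ of ordinals. We reserve the letter $\nu$ for the singular cut, when there is one.

Let $\Modu AP$ be the category of functors $P\to\Modu A$ and let $\sfD(AP)$ be its derived category. It is compactly generated, and we write $\sfD^\perf(AP)$ for the compact objects. An \emph{arc} is a pair of cuts $a<b$. The module $M_{(a,b)}$ has value $A$ on $b\setminus a$, with identity maps between these values, and is zero elsewhere. We put $M_{(a,a)}=0$ and $F_a=M_{(a,\infty)}$. Then $M_{(a,b)}=F_a/F_b$, and $F_{p^-}$ is the projective module represented by $p$.

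For a cut $c$ the functor $X\mapsto X_c=\colim_{p\in c}X(p)$ is exact and preserves coproducts, so it passes to derived categories. We have $(M_{(a,b)})_c=A$ if $a<c\le b$, and $(M_{(a,b)})_c=0$ otherwise. Writing $[c,d)=\{e\in\hP\mid c\le e<d\}$ for $c<d$, it follows that, when $A\ne0$,
\begin{equation}\label{eq_test}
(M_{(a,b)})_c\to (M_{(a,b)})_d \text{ is invertible}\iff [c,d)\text{ contains both or neither of }a,b .
\end{equation}

If $Q\subseteq P$, then left Kan extension, given by $p\mapsto\colim_{q\in Q,\,q\le p}X(q)$, is exact, and following it by its exact right adjoint, restriction, gives the identity. So it induces a fully faithful coproduct preserving functor
\begin{equation}\label{eq_kan}
\sfD(AQ)\longrightarrow\sfD(AP).
\end{equation}

A partition of a chain is \emph{non-crossing} if $a<c<b<d$, $a\sim b$ and $c\sim d$ together force all four elements into one block. We write $\NC(-)$ for the lattice of non-crossing partitions, with finer partitions being smaller.

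\subsection{Localising subcategories}

We write $\Loc(\sfT)$ and $\Thick(\sfT)$ for the collections of localising and thick subcategories of $\sfT$, and $\loc(\mathcal Y)$ and $\thick(\mathcal Y)$ for the subcategories generated by $\mathcal Y$. We quote three results. In the first two $\sfT$ is compactly generated.

\begin{enumerate}
\item[(L1)] If $\mathcal Y$ is a set of objects, then every $X\in\sfT$ lies in a triangle $X'\to X\to X''$ with $X'\in\loc(\mathcal Y)$ and $\Hom(\loc(\mathcal Y),X'')=0$. See \cite[Section~7.2]{KrLoc}.
\item[(L2)] If $\mathcal Y$ is a set of compact objects, then the compact objects of $\sfT$ lying in $\loc(\mathcal Y)$ are those of $\thick(\mathcal Y)$. See \cite[Lemma~2.2]{NeeK}.
\item[(L3)] If $A$ is noetherian, then $\sfL\mapsto(\add(k(\pp)\otimes_A\sfL))_\pp$ is an order isomorphism
\[
\Loc(\sfD(AP))\cong\prod_{\pp\in\Spec A}\Loc(\sfD(k(\pp)P)),
\]
with inverse $(\sfL_\pp)_\pp\mapsto\{X\mid k(\pp)\otimes_AX\in\sfL_\pp\text{ for all }\pp\}$. See \cite[Corollary~4.3]{AS}. In particular, $X\in\loc(\mathcal Y)$ if and only if $k(\pp)\otimes_AX\in\loc(k(\pp)\otimes_A\mathcal Y)$ for all $\pp$.
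\end{enumerate}

\subsection{Koszul duality}\label{ssec_koszul}

Let $R=A[x]/(x^2)$ and $S=A[y]$, with $x$ and $y$ in degree $1$. Then $\Gr S=\Modu A\ZZ$. Identifying $i$ with $i^-$ gives $\widehat\ZZ=\ZZ\sqcup\{\pm\infty\}$, and the singular cut is $-\infty$. Our labelling is the mirror image of the one in \cite{GS}: their point at infinity is our $\infty$.

The objects $T_i=\Sigma^iM_{(i,i+1)}$ are compact. The resolution $F_{i+1}\to F_i$ shows that $\Hom(T_i,\Sigma^nT_j)$ is $A$ if $n=0$ and $j\in\{i,i+1\}$, and is zero otherwise. These are also the morphisms between the twists of $R$, so Morita theory \cite{Keller} gives
\begin{equation}\label{eq_koszul}
\sfD(\Gr R)\cong\loc(M_{(i,i+1)}\mid i\in\ZZ)\subseteq\sfD(\Gr S),
\end{equation}
and likewise $\sfD^\perf(\gr R)\cong\thick(M_{(i,i+1)}\mid i\in\ZZ)$. If $A$ is regular noetherian, then the objects $\Sigma^iA(-i)$ generate $\sfD^{\mathrm b}(\gr R)$ as a thick subcategory. They form the usual tilting family of the BGG correspondence, so in this case $\sfD^{\mathrm b}(\gr R)\cong\sfD^\perf(\gr S)$.

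\section{Splitting off arcs}\label{sec_split}

In this section we work over $k$. Our aim is to show that, when $P$ is almost well-ordered, every non-zero complex has a shift of some $M_{(a,b)}$ as a summand.

For $X\in\sfD(kP)$ consider the graded vector spaces
\[
H(p)=H^*(X(p)),\qquad H_a=H^*(X_a)=\colim_{p\in a}H(p),\qquad H^a=\Hom(F_a,\Sigma^*X).
\]
All elements are taken to be homogeneous. We have $H^{p^-}=H(p)$ and $H^\infty=0$. For $a<b$ there are natural maps $H_a\to H_b$, $H^a\to H^b$ and $H^a\to H_b$. The last one factors through $H(p)$ for any $p\in b\setminus a$.

\begin{lem}\label{lem_split}
Let $a<b$. Suppose that $x\in H^a$ maps to zero in $H^b$, and that its image $z\in H_b$ does not lie in the image of $H_a$. Then a shift of $M_{(a,b)}$ is a summand of $X$.
\end{lem}
\begin{proof}
We may assume that $x$ has degree $0$. As $x\colon F_a\to X$ vanishes on $F_b$, it factors through a morphism $\bar x\colon M_{(a,b)}\to X$, and this sends $1\in(M_{(a,b)})_b$ to $z$.

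For a module $Y$ and a cut $c$ we have $\Hom(Y,M_{(-\infty,c)})=\Hom_k(Y_c,k)$. So $M_{(-\infty,c)}$ is injective and $\Hom(X,M_{(-\infty,c)})=\Hom_k(H^0(X_c),k)$. Choose a functional on $H^0(X_b)$ which kills the image of $H^0(X_a)$ and sends $z$ to $1$. By the exact sequence
\[
0\to M_{(a,b)}\to M_{(-\infty,b)}\to M_{(-\infty,a)}\to0
\]
it lifts to a morphism $r\colon X\to M_{(a,b)}$. Then $r\bar x$ induces the identity on $(M_{(a,b)})_b$. Since $\End(M_{(a,b)})=k$, it is the identity.
\end{proof}

\begin{prop}\label{prop_summand}
If $P$ is almost well-ordered, then every non-zero $X\in\sfD(kP)$ has a summand of the form $\Sigma^jM_{(a,b)}$ with $a<b$.
\end{prop}
\begin{proof}
Suppose that $X\neq0$ has no such summand. For a cut $b$ let $K_b\subseteq H_b$ consist of the elements which map to zero in $H(q)$ for every $q\notin b$. A non-zero $y\in H(q)$ has a \emph{death cut}
\[
b(y)=q^-\cup\{p\ge q\mid y\text{ has non-zero image in }H(p)\},
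\]
and the image of $y$ in $H_{b(y)}$ is a non-zero element of $K_{b(y)}$. In particular some $K_b$ is non-zero. A non-zero $z\in K_b$ has a \emph{birth cut}
\[
a(z)=\{p\in b\mid z\text{ is not in the image of }H(p)\}<b,
\]
and $z$ is not in the image of $H_{a(z)}$.

Call $b$ \emph{good} if $H^b\to\prod_{q\notin b}H(q)$ is injective. Regular cuts are good. We claim:
\begin{equation}\label{eq_star}
\text{if $b$ is good and $0\ne z\in K_b$, then $z$ is not in the image of $H^{a(z)}$.}
\end{equation}
Indeed, a preimage would vanish in $H(q)$ for all $q\notin b$, hence in $H^b$, and Lemma~\ref{lem_split} would provide a summand. If $a(z)=p^-$ is regular, then $z$ does come from $H(p)=H^{a(z)}$. So in the situation of \eqref{eq_star} the cut $a(z)$ is singular. If $P$ has no singular cut, then we have reached a contradiction. Otherwise $a(z)=\nu$.

We next show that $H(p)\to H(q)$ is surjective for $p\le q$ in $P\setminus\nu$. Let $0\ne y\in H(q)$. We use induction on $b=b(y)$, which is permitted by Lemma~\ref{lem_awo}. The cut $b$ is regular, so the image $z\in K_b$ of $y$ has birth cut $\nu$. Hence $z$ is the image of some $y'\in H(p)$. Subtracting the image of $y'$ from $y$ gives an element of $H(q)$ which vanishes in $H_b$. This element is zero or has a smaller death cut, so it comes from $H(p)$. Therefore so does $y$.

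Choose a coinitial descending sequence $(p_n)$ in $P\setminus\nu$. Then $F_\nu$ is the union of the $F_{p_n^-}$, and the tower $(H(p_n))_n$ has surjective transition maps. The Milnor sequence gives $H^\nu\cong\lim_nH(p_n)$. Thus $\nu$ is good, and $H^\nu\to H(p)$ is surjective for all $p\notin\nu$.

Now every cut is good. Take any $b$ and $0\neq z\in K_b$. Then $a(z)=\nu$, so $z$ comes from $H(p)$ for some $p\in b\setminus\nu$, and hence from $H^\nu$. This contradicts \eqref{eq_star}.
\end{proof}

\section{Subcategories and non-crossing partitions}\label{sec_class}

\subsection{Localising subcategories over a field}

Let $P$ be almost well-ordered.

\begin{defn}
A non-crossing partition of a complete chain is \emph{closed} if each block contains the infimum of each of its non-empty subsets. We use the same term for partitions of $\ZZ\sqcup\{-\infty\}$. The poset of closed non-crossing partitions is denoted by $\NC^{\cl}(-)$.
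\end{defn}

\begin{ex}
A non-crossing partition of $\ZZ\sqcup\{\pm\infty\}$ is closed precisely when any block containing arbitrarily negative integers also contains $-\infty$. There is no condition at $\infty$.
\end{ex}

For $\sfL\in\Loc(\sfD(kP))$ let $\sigma(\sfL)$ be the symmetric relation on $\hP$ in which $a\le b$ are related when $M_{(a,b)}\in\sfL$. For $\pi\in\NC^\cl(\hP)$ put
\[
\tau(\pi)=\loc(M_{(a,b)}\mid a<b\text{ lie in the same block of }\pi).
\]

\begin{lem}\label{lem_sigma}
The relation $\sigma(\sfL)$ is a closed non-crossing partition.
\end{lem}
\begin{proof}
For $a<b<c$ the exact sequence $0\to M_{(b,c)}\to M_{(a,c)}\to M_{(a,b)}\to0$ shows that if two of the three modules lie in $\sfL$, then so does the third. Thus $\sigma(\sfL)$ is an equivalence relation. For $a<c<b<d$ the exact sequence
\[
0\to M_{(c,d)}\to M_{(a,d)}\oplus M_{(c,b)}\to M_{(a,b)}\to0
\]
shows that it is non-crossing. If a non-empty subset of a block has no least element, then its infimum is $\nu$, and it contains a sequence $a_0>a_1>\cdots$ whose infimum is also $\nu$. The module $M_{(\nu,a_0)}$ is the union, and so the homotopy colimit, of the $M_{(a_n,a_0)}$. Hence it lies in $\sfL$.
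\end{proof}

To see that $\tau(\pi)$ contains no unexpected arcs we use the functors in \eqref{eq_test}.

\begin{lem}\label{lem_separate}
Let $\pi\in\NC^\cl(\hP)$, and let $a$ and $b$ lie in different blocks. Then there is an interval $[c,d)$ which is a union of blocks and contains exactly one of $a$ and $b$.
\end{lem}
\begin{proof}
Interchanging $a$ and $b$ if necessary, we may assume that the block $B$ of $b$ contains no singular cut. For a non-empty $B'\subseteq B$ let $U(B')$ be the set of cuts strictly greater than every element of $B'$. If $U(B')$ is non-empty, then it has a least element. Otherwise its infimum would be singular, and would be an upper bound for $B'$ which is not strict, so that it would belong to $B$.

Suppose first that $B$ has elements on both sides of $a$. Put
\[
c=\min U(\{e\in B\mid e<a\}),\qquad d=\min\{e\in B\mid e>a\},
\]
where the second minimum exists because $\pi$ is closed. Then $[c,d)$ is the gap of $B$ containing $a$. It does not contain $b$, and it is a union of blocks because no block crosses $B$.

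Otherwise $a$ lies outside the convex hull of $B$, and this hull is again a union of blocks. If $U(B)\ne\varnothing$, then the hull is $[\min B,\min U(B))$. If $U(B)=\varnothing$, then its complement is $[-\infty,\min B)$. In either case we have the required interval.
\end{proof}

\begin{thm}\label{thm_field}
Let $P$ be almost well-ordered. Then $\sigma$ and $\tau$ are inverse lattice isomorphisms
\[
\Loc(\sfD(kP))\cong\NC^\cl(\hP).
\]
Moreover, $X\in\tau(\pi)$ if and only if $X_c\to X_d$ is a quasi-isomorphism whenever $[c,d)$ is a union of blocks of $\pi$.
\end{thm}
\begin{proof}
Both maps preserve order, and $\tau\sigma(\sfL)\subseteq\sfL$. Given $X\in\sfL$, use (L1) to form a triangle $X'\to X\to X''$ with $X'\in\tau\sigma(\sfL)$ and $X''$ right orthogonal to $\tau\sigma(\sfL)$. Then $X''\in\sfL$. A summand $\Sigma^jM_{(a,b)}$ of $X''$ would lie in $\sfL$, hence in $\tau\sigma(\sfL)$, and so would be orthogonal to itself. By Proposition~\ref{prop_summand} we get $X''=0$. Thus $\tau\sigma(\sfL)=\sfL$.

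Let $\sfL_\pi$ consist of the complexes satisfying the condition in the last sentence of the theorem. It is localising, and $\sigma(\sfL_\pi)=\pi$ by \eqref{eq_test} and Lemma~\ref{lem_separate}. Hence $\tau(\pi)=\tau\sigma(\sfL_\pi)=\sfL_\pi$ and $\sigma\tau(\pi)=\pi$.
\end{proof}

\subsection{Thick subcategories}

Now let $P$ and $A$ be arbitrary. A subset of $\Spec A$ is \emph{Thomason} if it is a union of closed subsets with quasi-compact complement. Call a function $f\colon\Spec A\to\NC(P_\infty)$ \emph{Thomason} if $\{\pp\mid a\sim b\text{ in }f(\pp)\}$ is a Thomason subset for all $a,b\in P_\infty$. When $A$ is noetherian this just says that $f$ preserves order.

The following theorem is Thomason's \cite{Tho} when $P$ is a point. It is in \cite{AS} when $P$ is finite and $A$ is noetherian, and it is the main theorem of \cite{GS} when $P=\ZZ$ and $A$ is a field.

\begin{thm}\label{thm_thick}
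For every chain $P$ and every commutative ring $A$, the lattice $\Thick(\sfD^\perf(AP))$ is isomorphic to the lattice of Thomason functions $\Spec A\to\NC(P_\infty)$. A thick subcategory $\sfC$ corresponds to the function $f_\sfC$ for which $a<b$ lie in one block of $f_\sfC(\pp)$ if and only if $k(\pp)\otimes M_{(a,b)}\in\thick(k(\pp)\otimes\sfC)$.
\end{thm}
\begin{proof}
The category $\sfD^\perf(AP)$ is the directed union, via \eqref{eq_kan}, of the thick subcategories $\sfD^\perf(AQ)$ with $Q\subseteq P$ finite. These embeddings preserve $M_{(a,b)}$ for $a,b\in Q_\infty=\widehat Q$. Over a field every object of $\sfD^\perf(kQ)$ is a finite sum of shifts of such modules. So Theorem~\ref{thm_field} for finite chains and (L2) prove the statement when $A$ is a field.

For general $A$ and perfect $X$, let $f_X(\pp)$ be the partition corresponding to $\thick(k(\pp)\otimes X)$, and put $Z_X(a,b)=\{\pp\mid a\sim b\text{ in }f_X(\pp)\}$. Suppose that $X\in\sfD^\perf(AQ)$. Then the cuts outside $Q_\infty$ are singleton blocks. For $a\neq b$ in $Q_\infty$, Lemma~\ref{lem_separate} and \eqref{eq_test}, applied to $Q$, give
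\[
Z_X(a,b)=\bigcap\supp\cone(X_c\to X_d),
\]
where the intersection is over the intervals $[c,d)$ of $\widehat Q$ containing exactly one of $a$ and $b$. The cones are perfect over $A$. So $Z_X(a,b)$ is closed with quasi-compact complement, and its formation commutes with base change.

We claim that $f_X\le f_Y$ implies $X\in\thick(Y)$. For noetherian $A$ this follows from (L3) and (L2). In general, write $A$ as the directed union of finitely generated subrings $A_i$ over which $X$ and $Y$ have compatible models $X_i$ and $Y_i$. The subsets $N_i\subseteq\Spec A_i$ on which $f_{X_i}\le f_{Y_i}$ fails are constructible, and their inverse limit is empty. They are compact Hausdorff in the constructible topology, so some $N_i$ is empty. Then $X_i\in\thick(Y_i)$, and the claim follows by base change.

For a thick subcategory $\sfC$, the relation $f_\sfC(\pp)$ is the directed union of the $f_Y(\pp)$ with $Y\in\sfC$. So $f_\sfC$ is Thomason. Suppose that $f_X\le f_\sfC$. Only finitely many of the sets $Z_X(a,b)$ with $a<b$ are non-empty, and each is covered by the sets $Z_Y(a,b)$ with $Y\in\sfC$. By compactness of the constructible topology, $f_X\le f_Y$ for a single $Y\in\sfC$. Hence $\sfC=\{X\mid f_X\le f_\sfC\}$, and $\sfC\mapsto f_\sfC$ is an order embedding.

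Finally, let $f$ be Thomason and put $\sfC=\{X\mid f_X\le f\}$. This is thick, by the case of a field, and $f_\sfC\le f$. If $a<b$ are related in $f(\pp)$, choose a Koszul complex $K$ with $\pp\in\supp K\subseteq\{\mathfrak q\mid a\sim b\text{ in }f(\mathfrak q)\}$. Then $K\otimes M_{(a,b)}\in\sfC$, so $a\sim b$ in $f_\sfC(\pp)$. Thus $f_\sfC=f$.
\end{proof}

\subsection{The dual numbers}

We now specialise to $P=\ZZ$.

\begin{cor}\label{cor_dual}
Let $A$ be a commutative noetherian ring. There are lattice isomorphisms
\begin{align*}
\Loc(\sfD(\Gr A[y]))&\cong\Map(\Spec A,\NC^\cl(\ZZ\sqcup\{\pm\infty\})),\\
\Loc(\sfD(\Gr A[x]/(x^2)))&\cong\Map(\Spec A,\NC^\cl(\ZZ\sqcup\{-\infty\})),
\end{align*}
where $\Map$ denotes the set of all functions. The thick subcategories of $\sfD^\perf(\gr A[x]/(x^2))$ correspond to the order preserving maps $\Spec A\to\NC(\ZZ)$. If $A$ is regular, then those of $\sfD^{\mathrm b}(\gr A[x]/(x^2))$ correspond to the order preserving maps $\Spec A\to\NC(\ZZ\sqcup\{\infty\})$.
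\end{cor}
\begin{proof}
The first isomorphism follows from Theorem~\ref{thm_field} and (L3). Under it, the subcategory \eqref{eq_koszul} corresponds to the constant function whose value is the least closed partition relating all the integers. This partition has blocks $\ZZ\sqcup\{-\infty\}$ and $\{\infty\}$, which gives the second isomorphism. The remaining statements follow in the same way from Theorem~\ref{thm_thick} and Section~\ref{ssec_koszul}.
\end{proof}

The last statement confirms, for regular rings, the prediction made in \cite[Section~5]{GS}.

\begin{ex}
Let $A=k$. The partition whose only non-singleton block is $\{-\infty,0\}$ corresponds to the localising subcategory of $\sfD(\Gr k[x]/(x^2))$ generated by one simple module. This subcategory contains no non-zero perfect complex.
\end{ex}

\section{Proper classes of localising subcategories}\label{sec_proper}

We turn to chains which are not almost well-ordered. We shall construct non-zero localising subcategories all of whose non-zero objects are as large as we please.

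\subsection{Complete bricks}

Let $\sfA$ be a Grothendieck category and let $V\in\sfA$. A \emph{$V$-filtration} of $X$ is a well-ordered chain of subobjects $0=X_0\subseteq X_1\subseteq\cdots\subseteq X_\mu=X$ such that $X_{i+1}/X_i\cong V$ for all $i<\mu$ and $X_i=\bigcup_{j<i}X_j$ at limit ordinals. Let $\Filt(V)$ be the full subcategory of objects admitting a $V$-filtration. It is closed under extensions and coproducts, and it contains the quotients $X/X_i$.

\begin{defn}\label{defn_brick}
We call $V$ a \emph{complete brick} if there are exact coproduct preserving functors $U_n$ from $\sfA$ to abelian groups, and natural transformations $\cdots\to U_2\to U_1\to U_0$, such that:
\begin{enumerate}
\item[(B1)] $\End(V)$ is a division ring;
\item[(B2)] each $U_nV\to U_0V$ is injective, and $U_0V\to\lim_nU_0V/U_nV$ is bijective;
\item[(B3)] if $f\colon V\to X$ is a morphism with $X\in\Filt(V)$, and $U_nf=0$ for some $n$, then $f=0$.
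\end{enumerate}
\end{defn}

\begin{lem}\label{lem_separated}
Assume {\rm(B2)} and let $X\in\Filt(V)$. Then each $U_nX\to U_0X$ is injective, and $\bigcap_nU_nX=0$.
\end{lem}
\begin{proof}
Injectivity is preserved by extensions and directed unions. Suppose that $0\ne w\in\bigcap_nU_nX$, and choose $i$ with $w\in U_0X_{i+1}\setminus U_0X_i$. Injectivity for $X/X_{i+1}$ shows that $w\in U_nX_{i+1}$ for all $n$. So the non-zero image of $w$ in $U_0(X_{i+1}/X_i)\cong U_0V$ lies in $\bigcap_nU_nV$, which is zero.
\end{proof}

The next lemma is where completeness is used.

\begin{lem}\label{lem_schur}
Let $V$ be a complete brick, let $(X_i)$ be a $V$-filtration of $X$, and let $f\colon V\to X$ be non-zero. Then $f$ is a monomorphism, and $X_{i+1}=X_i\oplus f(V)$ for some $i$.
\end{lem}
\begin{proof}
Let $\iota>0$ be the least ordinal with $f(V)\subseteq X_\iota$. If $\iota=i+1$, then $V\to X_{i+1}/X_i$ is non-zero, hence invertible by (B1), and we are done. Suppose that $\iota$ is a limit ordinal. Write $f_i\colon V\to X/X_i$ for the induced morphisms, and use the same symbols for their images under $U_0$. For $i<\iota$ the map $f_i$ is non-zero on every $U_nV$, by (B3) and Lemma~\ref{lem_separated}.

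Put $n_0=0$ and $i_0=0$. Given $n_j$ and $i_j<\iota$, choose $w_j\in U_{n_j}V$ with $f_{i_j}(w_j)\neq0$. By Lemma~\ref{lem_separated} there is an $n_{j+1}>n_j$ with
\begin{equation}\label{eq_notin}
f_{i_j}(w_j)\notin U_{n_{j+1}}(X/X_{i_j}).
\end{equation}
As $\iota$ is a limit ordinal, there is an $i_{j+1}$ with $i_j<i_{j+1}<\iota$ and $f(w_j)\in U_0X_{i_{j+1}}$.

By (B2) there is a $w\in U_0V$ with $w-(w_0+\cdots+w_j)\in U_{n_{j+1}}V$ for all $j$. Let $i=\sup_ji_j$. The map $f_i$ kills every $w_j$, so $f_i(w)\in\bigcap_nU_n(X/X_i)=0$. Thus $f(w)\in U_0X_i$, and so $f(w)\in U_0X_{i_j}$ for some $j$. Now $f_{i_j}$ kills $w$ and $w_0,\dots,w_{j-1}$. Therefore
\[
f_{i_j}(w_j)=-f_{i_j}\bigl(w-(w_0+\cdots+w_j)\bigr)\in U_{n_{j+1}}(X/X_{i_j}),
\]
contrary to \eqref{eq_notin}.
\end{proof}

\begin{prop}\label{prop_wide}
If $V$ is a complete brick, then $\Filt(V)$ is closed under kernels and cokernels. Consequently, every non-zero object of $\loc(V)\subseteq\sfD(\sfA)$ has a cohomology object containing a copy of $V$.
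\end{prop}
\begin{proof}
Let $g\colon X\to Y$ be a morphism in $\Filt(V)$, and fix $V$-filtrations $(X_i)$ and $(Y_j)$. Call $Z\subseteq Y$ \emph{tight} if, for every $j$, the image of $Z\cap Y_{j+1}$ in $Y_{j+1}/Y_j$ is zero or everything. Equivalently, each factor $Y_{j+1}/Y_j$ is either left unchanged or killed on passing to $Y/Z$. In that case the images of the $Y_j$ form a $V$-filtration of $Y/Z$, once repetitions are deleted.

A directed union of tight subobjects is tight, since directed colimits are exact. If $Z$ is tight and $f\colon V\to Y/Z$ is non-zero, then by Lemma~\ref{lem_schur} the map $f$ is a monomorphism, and dividing by $f(V)$ kills one factor of $Y/Z$ and leaves the others unchanged. So the preimage of $f(V)$ in $Y$ is tight.

By transfinite induction every $g(X_i)$ is tight, and every induced map
\[
g_i\colon X_{i+1}/X_i\to Y/g(X_i)
\]
is zero or a monomorphism. The first assertion gives $\coker g\in\Filt(V)$. If $N=\ker g$, then $(N\cap X_{i+1})/(N\cap X_i)\cong\ker g_i$ is $V$ or $0$, so $N\in\Filt(V)$.

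It follows that the complexes whose cohomology objects lie in $\Filt(V)$ form a localising subcategory. It contains $V$, and every non-zero object of $\Filt(V)$ has $V$ as a subobject.
\end{proof}

\subsection{Generic bases}

We obtain bricks by choosing a basis in sufficiently general position. Given a basis $B$ and an endomorphism $f$, write $f_{b'b}$ for the coefficient of $b'$ in $f(b)$.

\begin{lem}\label{lem_basis}
Let $\Omega$ be a vector space of uncountable dimension $\kappa$ over a field $K$. Let $\mathcal E$ be a set of at most $\kappa$ non-scalar endomorphisms of $\Omega$, and let $v\colon K^\times\to\ZZ$ be any function. Let $B_0\subseteq\Omega$ be a linearly independent set with $|B_0|<\kappa$, equipped with a function $\deg\colon B_0\to\NN$. Then these extend to a basis $B$ and a function $\deg\colon B\to\NN$, all of whose fibres have cardinality $\kappa$, such that for each $f\in\mathcal E$ there are $b,b'\in B$ with
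\[
f_{b'b}\neq0\quad\text{and}\quad\deg b>\deg b'+v(f_{b'b}).
\]
\end{lem}
\begin{proof}
We may assume that $\mathcal E\neq\varnothing$. List $\mathcal E$, with repetitions allowed, in a sequence of length $\kappa$. We enlarge $B_0$ recursively, adjoining countably many vectors at each stage. At the stage belonging to $f$, the vectors already chosen span a subspace $Z$ of dimension less than $\kappa$.

If there is a $b$ such that $b$ and $f(b)$ are linearly independent modulo $Z$, then adjoin $b$ and $b'=f(b)$, with $\deg b'=0$ and $\deg b>v(1)$.

Otherwise $f(w)\in Kw+Z$ for all $w\notin Z$. For $z\in Z$ and $w\notin Z$ we get $f(z)=f(w+z)-f(w)\in Kw+Z$, and varying $w$ shows that $f(Z)\subseteq Z$. Every non-zero vector of $\Omega/Z$ is an eigenvector of $f$, so $f$ acts on $\Omega/Z$ as a scalar $c$. The map $g=f-c$ is non-zero and has image in $Z$, so its kernel has dimension $\kappa$. Choose $w$ with $g(w)\ne0$, and adjoin some $b\in(w+\ker g)\setminus Z$. Then $f(b)=cb+g(w)$, so $f_{b'b}\ne0$ for some previously chosen $b'$. Take $\deg b>\deg b'+v(f_{b'b})$.

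In either case, finish the stage by adjoining one further independent vector of each degree. After all $\kappa$ stages, extend to a basis, with arbitrary degrees for the new vectors. This does not affect the coefficients already arranged.
\end{proof}

From now on let $\lambda>|k|$ be an uncountable strong limit cardinal of countable cofinality, and put $\kappa=2^\lambda$. There is a proper class of such $\lambda$, distinct ones give distinct $\kappa$, and $\lambda^{\aleph_0}=\kappa$. Let $E$ be a $k$-vector space of dimension $\lambda$, and put
\[
W=E[[t]]=\prod_{n\ge0}Et^n .
\]
Each $t^nW$ has cardinality and dimension $\kappa$, whereas $|W/t^nW|\le\lambda$. A linear endomorphism of $W$ preserving all $t^nW$ is determined by the maps it induces on the quotients $W/t^nW$. So there are at most $(\lambda^\lambda)^{\aleph_0}=\kappa$ such endomorphisms.

\begin{lem}\label{lem_G}
There are subspaces $W=G^0\supseteq G^1\supseteq\cdots$ such that:
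\begin{enumerate}
\item $\bigcap_mG^m=0$;
\item $t^nW+G^m=W$ for all $m$ and $n$;
\item every $k$-linear endomorphism of $W$ which preserves all $t^nW$ and all $G^m$ is a scalar;
\item there is a $k$-linear endomorphism $z$ of $W$ with $z^mW=G^m$ for all $m$.
\end{enumerate}
\end{lem}
\begin{proof}
For each $m$, each $n$ and each coset of $t^nW$, choose a vector in the coset and give it degree $m$. There are $\lambda$ choices to make, and each coset spans a space of dimension $\kappa$, so the vectors can be taken to be linearly independent. Call the resulting set $B_0$. Apply Lemma~\ref{lem_basis} with $K=k$, $\Omega=W$ and $v=0$, taking for $\mathcal E$ the non-scalar endomorphisms preserving all $t^nW$. Let $G^m$ be the span of the basis vectors of degree at least $m$.

Then (1) is clear, and (2) holds by the choice of $B_0$. For each $f\in\mathcal E$ there is a $b$ with $f(b)\notin G^{\deg b}$, which gives (3). For (4), let $z$ map the basis vectors of degree $m$ bijectively to those of degree $m+1$.
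\end{proof}

\subsection{Two descending sequences}

\begin{thm}\label{thm_proper}
Let $A$ be a non-zero commutative ring, and let $P$ be a chain which is not almost well-ordered. Then $\sfD(AP)$ has a proper class of localising subcategories, each generated by a single module.
\end{thm}
\begin{proof}
By \eqref{eq_kan} we may assume that $P=\{\cdots<p_1<p_0<\cdots<q_1<q_0\}$. Let $k$ be a quotient field of $A$ by a maximal ideal. With $\lambda$, $W$ and $G^m$ as above, define $V=V_\lambda\in\Modu AP$ by
\[
V(p_n)=t^nW,\qquad V(q_m)=W/G^m,
\]
with the evident inclusions and projections. We check that $V$ is a complete brick for the functors $U_nX=X(p_n)$.

An endomorphism of $V$ is the same thing as a $k$-linear endomorphism of $W$ preserving all $t^nW$ and all $G^m$. So $\End(V)=k$ by Lemma~\ref{lem_G}(3), which is (B1). Condition (B2) holds by the definition of $W$.

For (B3), let $X$ have a $V$-filtration $(X_i)$. The map $X(p_0)\to\prod_mX(q_m)$ is injective. Indeed, a non-zero $w$ lies in $X_{i+1}(p_0)\setminus X_i(p_0)$ for some $i$. By Lemma~\ref{lem_G}(1) its image in $X_{i+1}/X_i\cong V$ is still non-zero at some $q_m$, so $w$ has non-zero image in $X_{i+1}(q_m)\subseteq X(q_m)$. Now suppose that $f\colon V\to X$ vanishes at $p_n$. The maps $V(p_n)\to V(q_m)$ are surjective by Lemma~\ref{lem_G}(2), so $f$ vanishes at every $q_m$. By the injectivity just proved it vanishes at $p_0$, and then at every $p_l$ by Lemma~\ref{lem_separated}.

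By Proposition~\ref{prop_wide}, the cohomology of any non-zero object of $\loc(V_\lambda)$ has cardinality at least $2^\lambda$. As $V_\lambda$ has cardinality $2^\lambda$, the subcategories $\loc(V_\lambda)$ are pairwise distinct.
\end{proof}

Theorem~\ref{thm_field}, (L3) and Theorem~\ref{thm_proper} together give our main result.

\begin{cor}\label{cor_dichotomy}
Let $A$ be a non-zero commutative noetherian ring and let $P$ be a chain. The localising subcategories of $\sfD(AP)$ form a set if and only if $P$ has no subset of order type $\omega^*+\omega^*$. In that case there is a lattice isomorphism
\[
\Loc(\sfD(AP))\cong\Map(\Spec A,\NC^\cl(\hP)).
\]
\end{cor}

\section{Some comments on more generators}\label{sec_more}

Another way to go beyond the dual numbers is to add generators. Complete bricks show that this also leads at once to a proper class. Let $\Theta_n$ be the quiver with two vertices and $n$ parallel arrows.

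\begin{thm}\label{thm_kronecker}
The category $\sfD(\QCoh\PP^1_k)$ has a proper class of localising subcategories, and so does $\sfD(\Modu k\Theta_n)$ for every $n\ge2$.
\end{thm}
\begin{proof}
As in the proof of Theorem~\ref{thm_proper}, it is enough to find, for each $\lambda$, a complete brick of cardinality $2^\lambda$. For a sheaf we measure the cardinality of the generic stalk.

Cover $\PP^1$ by $\Spec k[t]$ and $\Spec k[s]$, where $s=t^{-1}$. Put $K=k(t)$ and $\Omega=W[t^{-1}]$. This is a $K$-vector space of dimension $\kappa$. Apply Lemma~\ref{lem_basis} with $B_0=\varnothing$, taking for $v$ the order of vanishing at $s=0$, and for $\mathcal E$ the non-scalar $K$-linear endomorphisms of $\Omega$ which preserve $W$. There are at most $\kappa$ of these, as they are determined by their restrictions to $W$ and preserve each $t^nW$. Let
\[
\Lambda=\bigoplus_{b\in B}k[s]\,s^{-\deg b}\,b\subseteq\Omega .
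\]
The inequality in Lemma~\ref{lem_basis} ensures that no element of $\mathcal E$ preserves $\Lambda$.

The $k[s]$-module $\Lambda$ and the $k[t]$-module $W\cap\Lambda[s^{-1}]$ both localise to $\Lambda[s^{-1}]$ on the overlap. So they define a torsion-free quasi-coherent sheaf $V$. Its generic stalk is $\Omega$ and its stalk at $t=0$ is $W$. An endomorphism of $V$ is determined by a $K$-linear endomorphism of $\Omega$ which preserves $W$ and $\Lambda$, and this must be a scalar $c\in K$. Since $c\Lambda\subseteq\Lambda$ we have $c\in k[s]$, and since $cW\subseteq W$ the function $c$ is regular at $t=0$. Thus $\End(V)=k$.

Let each $U_n$ be the stalk functor at $t=0$, with $U_{n+1}\to U_n$ given by multiplication by $t$. Then (B2) holds. Every sheaf in $\Filt(V)$ is torsion-free, so a morphism into it which vanishes on one stalk is zero. This gives (B3), and proves the assertion for $\PP^1$. The case $n=2$ follows from Beilinson's equivalence $\sfD(\QCoh\PP^1_k)\cong\sfD(\Modu k\Theta_2)$; see \cite{Bei}.

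For $n\ge3$, let $V$ be the representation with $W$ at both vertices and with arrows $1,t,z,0,\dots,0$, where $z$ is as in Lemma~\ref{lem_G}(4). An endomorphism of $V$ is a linear map $W\to W$ commuting with $t$ and $z$, and so is a scalar by Lemma~\ref{lem_G}(3). The representations whose first arrow is invertible form a subcategory which is closed under kernels, cokernels, extensions and coproducts, and which is equivalent to the category of modules over a free algebra on $n-1$ generators. So we may work in this module category. Let each $U_n$ be the forgetful functor to abelian groups, with $U_{n+1}\to U_n$ given by the action of the first generator. Then (B2) holds because this generator acts on $V$ as $t$, and (B3) holds because the forgetful functor is faithful.
\end{proof}

The localising subcategories of $\sfD(\QCoh\PP^1_k)$ classified in \cite{KS} form a set, so Theorem~\ref{thm_kronecker} shows that there are others.

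\begin{cor}
Let $\Gamma$ be the exterior algebra or the polynomial algebra over $k$ on $n\ge1$ generators of degree $1$. The localising subcategories of $\sfD(\Gr\Gamma)$ form a set if and only if $n=1$.
\end{cor}
\begin{proof}
The case $n=1$ is Corollary~\ref{cor_dual}. In general the compact projective $\Gamma\oplus\Gamma(1)$ has endomorphism algebra $k\Theta_n$, so by \cite{Keller} it generates a localising subcategory equivalent to $\sfD(\Modu k\Theta_n)$. For $n\ge2$ we conclude by Theorem~\ref{thm_kronecker}.
\end{proof}

\begin{thebibliography}{Nee92b}

\bibitem[AS16]{AS} B.~Antieau and G.~Stevenson, \emph{Derived categories of representations of small categories over commutative noetherian rings}, Pacific J. Math. \textbf{283} (2016); arXiv:1507.00456.

\bibitem[Bei78]{Bei} A.~A. Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. \textbf{12} (1978).

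\bibitem[GT12]{GT} R.~G\"obel and J.~Trlifaj, \emph{Approximations and endomorphism algebras of modules}, second edition, De Gruyter, 2012.

\bibitem[GS18]{GS} S.~Gratz and G.~Stevenson, \emph{On the graded dual numbers, arcs, and non-crossing partitions of the integers}, J. Algebra \textbf{515} (2018); arXiv:1611.02070.

\bibitem[GZ23]{GZ} S.~Gratz and A.~Zvonareva, \emph{Lattices of t-structures and thick subcategories for discrete cluster categories}, J. Lond. Math. Soc. \textbf{107} (2023); arXiv:2110.08606.

\bibitem[IT09]{IT} C.~Ingalls and H.~Thomas, \emph{Noncrossing partitions and representations of quivers}, Compos. Math. \textbf{145} (2009).

\bibitem[IK13]{IK} S.~B. Iyengar and H.~Krause, \emph{The Bousfield lattice of a triangulated category and stratification}, Math. Z. \textbf{273} (2013); arXiv:1105.1799.

\bibitem[Kel94]{Keller} B.~Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{27} (1994).

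\bibitem[Kra10]{KrLoc} H.~Krause, \emph{Localization theory for triangulated categories}, in: Triangulated categories, London Math. Soc. Lecture Note Ser. \textbf{375}, Cambridge Univ. Press, 2010.

\bibitem[KS17]{KS} H.~Krause and G.~Stevenson, \emph{The derived category of the projective line}, arXiv:1709.01717.

\bibitem[Nee92a]{NeeChro} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology \textbf{31} (1992).

\bibitem[Nee92b]{NeeK} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992).

\bibitem[Rin76]{RiSpecies} C.~M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976).

\bibitem[Rin99]{RiWild} C.~M. Ringel, \emph{Tame algebras are wild}, Algebra Colloq. \textbf{6} (1999).

\bibitem[She75]{She} S.~Shelah, \emph{Existence of rigid-like families of abelian $p$-groups}, in: Model theory and algebra, Lecture Notes in Math. \textbf{498}, Springer, 1975.

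\bibitem[Tho97]{Tho} R.~W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. \textbf{105} (1997).

\end{thebibliography}

\end{document}
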